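\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Symmetry breaking in the vanishing viscosity limit]
{Symmetry breaking in the vanishing viscosity limit under exponentially small three-dimensional perturbations}
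\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the vanishing viscosity limit of the unforced Navier--Stokes equations can break two-dimensional symmetry, and we find the size of the perturbation needed in our examples. For every large $p$ we construct a compactly supported steady Euler flow on $\R^2\times\T$, independent of the vertical variable, with vorticity in weak $L^p$. All Leray--Hopf solutions whose data lie within $\exp(-C\nu^{-1/p})$ of this flow converge to it. Along a sequence of viscosities, smooth perturbations of size at most $\exp(-c\nu^{-1/p})$ give solutions which converge strongly to a genuinely three-dimensional Euler flow. That flow conserves energy and is H\"older continuous with every exponent below $1-2/p$. Thus the exponential closeness assumed in the symmetry theorem of Bardos, Lopes Filho, Niu, Nussenzveig Lopes and Titi cannot be replaced by any power of the viscosity in this setting.
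\end{abstract}

\maketitle

\section{Introduction}

An incompressible fluid on which no force acts is governed by
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u=-\nabla P+\nu\Delta u,\qquad \dv u=0.
\end{equation}
These are the Navier--Stokes equations if $\nu>0$ and the Euler equations if $\nu=0$. We pose them in $\cC=\R^2\times\T$, where $\T=\R/2\pi\mathbb Z$. As in \cite{BLNNT}, a velocity field is called \emph{two-dimensional} if its three components are independent of $x_3$.

Bardos, Lopes Filho, Niu, Nussenzveig Lopes and Titi \cite{BLNNT} proved that Leray--Hopf solutions with two-dimensional data remain two-dimensional, while weak solutions of the Euler equations need not. They proposed \emph{viscosity solutions} as the decisive inviscid class. These are limits of Leray--Hopf solutions whose data $u_0^\nu$ converge to $u_0$ in $L^2$. Their Theorem 4.4, stated for the periodic box, says that such a limit keeps the symmetry if $\|u_0^\nu-u_0\|_{L^2}=o(e^{-C/\nu^4})$. This leaves two questions. Can a viscosity solution break the symmetry at all? If so, is an exponential condition really needed to prevent it?

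We answer both questions affirmatively. For each sufficiently large $p$ we construct a compactly supported, two-dimensional, steady Euler flow $u_0$ with $|\nabla u_0|\le C(x_1^2+x_2^2)^{-1/p}$ and with the following properties; see Theorem \ref{main}.
\begin{enumerate}
\item[(i)] If $\|u_0^\nu-u_0\|_{L^2}\le\exp(-C\nu^{-1/p})$, then all Leray--Hopf solutions with data $u_0^\nu$ converge to $u_0$ on $[0,1]$.
\item[(ii)] Along a sequence $\nu\to0$ there are data with $\|u_0^\nu-u_0\|_{H^m}\le\exp(-c\nu^{-1/p})$, eventually for every $m$, whose solutions converge strongly to an Euler flow that depends on $x_3$.
\end{enumerate}
The two thresholds differ only in the constant. The limit in (ii) conserves energy, and its H\"older exponent can be made as close to $1$ as we wish. For Lipschitz flows, weak-strong uniqueness \cite{Li} excludes this behavior.

Earlier examples of inviscid symmetry breaking come from convex integration. Wiedemann \cite{Wi} obtained examples with non-increasing energy, and read the contrast with \cite{BLNNT} as evidence that vanishing viscosity is a selection principle. For shear flows with unperturbed data, selection was proved in \cite{BTW}. In the opposite direction, Albritton, Colombo and Mescolini \cite{ACM} found a threshold for selection, polynomial in $\nu$, near Vishik's solutions \cite{Vi} of the \emph{forced} planar equations. The idea that tiny errors at small scales reach large scales in a time independent of the viscosity goes back to Lorenz \cite{Lo}; see \cite{BMEG} for its connection with thermal noise.

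Our datum is a family of nested unstable vortex rings, each of which sets off the next larger one. Cascades of this kind were recently used to prove non-uniqueness for the unforced planar Euler equations by Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}, Choi \cite{Ch} and Coiculescu \cite{Co}. The concentric rings of \cite{Co} and the neutral vortices of \cite{HQSZ2} are the constructions closest to ours. Those results concern inviscid planar flow. Non-uniqueness of unforced Leray--Hopf solutions at fixed viscosity is proved in \cite{HWY,HQSZ3}; by \cite{BLNNT} it cannot occur for two-dimensional data. What we add is the passage through the inviscid limit, the loss of two-dimensionality, and the matching exponential thresholds. We are not aware of an earlier viscosity solution which breaks this symmetry.

The proof has three ingredients. First, the perturbation is helical. Near the axis a helical flow is almost planar \cite{LMNNT}, and its angular dependence is also a dependence on $x_3$. Second, we control the rings which have already become nonlinear by a weighted vorticity estimate that is uniform in $\nu$. Inviscid helical flows without swirl transport their vorticity \cite{Du,ET}, but viscosity creates swirl of order $\nu$, as observed in \cite{JLNN}. We treat this swirl as a small cross-diffusion. Third, the growth rates of consecutive rings differ by a small fraction $\eps$. The signal sent by a ring while it is still linear is then amplified by $1/\eps$, and nothing the ring does afterwards can cancel it.

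Section 2 contains definitions and three linear lemmas. Section 3 proves the viscous stability and instability theorems, Section 4 passes to the inviscid limit, and Section 5 discusses what remains open.

\section{Preliminaries}

Leray--Hopf solutions are understood as in \cite{BLNNT}: weak solutions in $C_w([0,1];L^2)\cap L^2(0,1;H^1)$ which satisfy the energy inequality.

\begin{defn}
A weak solution of the Euler equations on $[0,1]\times\cC$ with datum $u_0$ is a \emph{viscosity solution} if it is the weak-star limit in $L^\infty(0,1;L^2)$ of Leray--Hopf solutions with viscosities $\nu_j\to0$ and data converging to $u_0$ in $L^2$.
\end{defn}

Write $x=(x',x_3)$, let $(r,\theta)$ be the polar coordinates of $x'$, and put $x^\perp=(-x_2,x_1,0)$ and $\xi=x^\perp+e_3$. The horizontal and radial parts of a vector field $v$ are $v_h$ and $v_r$. A function is \emph{symmetric} if it satisfies $\xi\cdot\nabla f=0$ and is invariant under rotation by $\pi/2$ about the axis. A vector field is symmetric if its cylindrical components are.

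We identify a symmetric function with its trace on $\{x_3=0\}$, where $\partial_3=-\partial_\theta$, and $\|\cdot\|_q$ denotes the $L^q$ norm on this plane. We write $f^\#$ for $f$ minus its average in $x_3$. A symmetric divergence-free field which is independent of $x_3$ has zero radial component.

For a function $f=\sum f_l(r)e^{il\theta}$ on $\R^2=\mathbb C$ with $l\in4\mathbb Z$, let $\cT f$ be the radial component of the planar Biot--Savart velocity of $f$. It has zero angular mean, and for $l>0$
\begin{equation}\label{T}
\cT f(x)=\frac1{2\pi|x|}\int\im\frac{x^4}{x^4-y^4}\,f(y)\,dy,\qquad
(\cT f)_l(r)=\frac i{2r}\int_0^\infty\Big(\frac{r_<}{r_>}\Big)^lf_l(r')\,r'dr',
\end{equation}
where $r_<=\min(r,r')$ and $r_>=\max(r,r')$. We also set $\cM(f)=\int\bar y^4f(y)\,dy$.

We begin with one unstable ring. It is a smoothing of the classical annular vortex patch; compare \cite{CFMS}.

\begin{lemma}\label{ring}
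There are an annulus $\cA=\{1/2\le|y|\le2L\}$ and a smooth radial function $g$ such that $g$ and $\Theta(r)=r^{-2}\int_0^rg(r')r'dr'$ are supported in $\cA$, and the following holds. There are $\lambda\in\mathbb C$ with $\re\lambda=1$, a smooth function $\zeta_*$ of the form $f(r)e^{4i\theta}$ supported in $\cA$, and a bounded linear functional $\ell$ on $L^4(\cA)$ which depends only on the mode $l=4$. If $h$ is real with modes in $4\mathbb Z\setminus\{0\}$ and
\[
\partial_s\zeta+\Theta\partial_\theta\zeta=-g'(\cT\zeta+h),\qquad
\frac{da}{ds}=\lambda a+\ell(h),\qquad \zeta(0)=2\re(a(0)\zeta_*),
\]
then
\begin{equation}\label{stable}
\|\zeta(s)-2\re(a(s)\zeta_*)\|_2\le C\int_0^se^{(s-s')/3}\|h(s')\|_{L^4(\cA)}\,ds'.
\end{equation}
Moreover $\cT\zeta_*\not\equiv0$ on $\cA$, and
$c_*:=\frac i{4\pi}\cM(\zeta_*)\,\ell(r^{-5}e^{4i\theta})\ne0$.
\end{lemma}

\begin{proof}
Let $\mu_1,\mu_2$ be smooth probability densities on $(0,\infty)$ supported in short intervals $I_1,I_2$ around $2^{-1/2}$ and $1$. Let $g_0$ be compactly supported with $g_0'=\mu_1-\mu_2$, and put $g=g_0-L^{-2}g_0(\cdot/L)$. Then $g$ has zero mean on $\R^2$, which gives the support of $\Theta$. Write $\zeta=-g'\varphi/r$. For $l>0$ the equation becomes $\partial_s\varphi_l=\mathcal L_l\varphi_l+rh_l$ in $L^2(|g'|dr)$, where
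\[
\mathcal L_l\varphi=-il\Theta\varphi-\frac i2\int\Big(\frac{r_<}{r_>}\Big)^lg'(r')\varphi(r')\,dr'.
\]
Let $\kappa$ denote quantities which tend to zero, uniformly in $l$, as $L\to\infty$ and the intervals shrink. The measure $|g'|dr$ has mass $2L^{-2}$ outside $I_1\cup I_2$, so all blocks of the integral operator which involve that set have norm $\kappa$. The multiplication operator and the diagonal blocks on $I_1$ and $I_2$ are skew-adjoint. For $l\ge8$ the two remaining blocks give
$\re\langle\mathcal L_l\varphi,\varphi\rangle\le(\frac1{32}+\kappa)\|\varphi\|^2$.

For $l=4$, note that $\Theta=\kappa$ on $I_1$ and $\Theta=\frac14+\kappa$ on $I_2$. So $\mathcal L_4$ is within $\kappa$ in norm of a normal operator. On the span of the indicators of $I_1$ and $I_2$ this operator is the matrix
\[
\begin{pmatrix}-i/2&i/8\\-i/8&-i/2\end{pmatrix},\qquad\text{with eigenvalues }\pm\tfrac18-\tfrac i2,
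\]
and on the orthogonal complement it is skew-adjoint. Hence $\mathcal L_4$ has a simple eigenvalue $\lambda$ near $\frac18-\frac i2$, and the rest of its spectrum has real part at most $\kappa$. Fix $L$ and the intervals so that $\kappa$ is small, and multiply $g$ by a constant so that $\re\lambda=1$. On the spectral complement, and on all modes $l\ge8$, the growth is then at most $Ce^{s/3}$.

Let $\varphi_*$ be the eigenfunction. Since $\mathcal L_4$ is symmetric for the nondegenerate bilinear form $\int g'\varphi\psi\,dr$, we have $\int g'\varphi_*^2\,dr\ne0$, and \eqref{stable} holds with
\[
\zeta_*=-g'r^{-1}\varphi_*e^{4i\theta},\qquad
\ell(h)=\int g'\varphi_*\,rh_4\,dr\Big/\int g'\varphi_*^2\,dr .
\]
The function $\Psi=\int(r_</r_>)^4g'\varphi_*\,dr'$ satisfies $(\lambda+4i\Theta)\varphi_*=-\frac i2\Psi$ and $\Psi''+\Psi'/r-16\Psi/r^2=-8g'\varphi_*/r$. It is therefore a nonzero solution of a linear second order equation with smooth coefficients on $(0,\infty)$, and vanishes on no interval. It equals $r^4\int g'\varphi_*r'^{-4}dr'$ for small $r$ and $r^{-4}\int g'\varphi_*r'^4dr'$ for large $r$. Both integrals are thus nonzero, which gives $c_*\ne0$. Finally, $(\cT\zeta_*)_4=-i\Psi/2r$.
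\end{proof}

From now on $g$ is fixed, and $C$ denotes constants which depend only on $g$.

For a pair $Z=(\omega,\chi)$ of symmetric functions and a symmetric divergence-free field $u$, put $\mathcal D=\partial_t+u\cdot\nabla-\nu\Delta$ and
\[
B[Z]=\omega\xi+\nu\nabla\chi\times e_3,\qquad
\cP_uZ=\big(\mathcal D\omega-\nu(\nabla\chi\times e_3)\cdot\nabla u_3,\ \mathcal D\chi+2\omega\big).
\]
The field $B[Z]$ is divergence-free. With $[u,B]=u\cdot\nabla B-B\cdot\nabla u$, we have
\begin{equation}\label{vort}
(\partial_t-\nu\Delta)B[Z]+[u,B[Z]]=B[\cP_uZ].
\end{equation}
Indeed, $[u,\omega\xi]=(u\cdot\nabla\omega)\xi$ and $\Delta(\omega\xi)=(\Delta\omega)\xi-2\nabla\omega\times e_3$. For $H=\nabla\chi\times e_3$ we have $\xi\times H=\nabla\chi$. Taking the Lie derivative along $u$ gives $\xi\times[u,H]=\nabla(u\cdot\nabla\chi)$. Comparing third components, we find $[u,H]=\nabla(u\cdot\nabla\chi)\times e_3-(H\cdot\nabla u_3)\xi$, and \eqref{vort} follows. When $B[Z]$ is the vorticity of $u$, the function $\nu\chi$ is the helical swirl $u\cdot\xi$.

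We measure pairs by
\[
\|Z\|_{R}=\big\|W_R\,(|\omega|+|\chi|+\nu|\nabla\chi|)\big\|_4,\qquad W_R=\max(1,r/R)^{10}.
\]
For bounded $u$, Duhamel's formula solves $\cP_uZ=S$ uniquely in this space. The next estimate does not depend on $\nu$ or on derivatives of $u$.

\begin{lemma}\label{energy}
There is $c_0>0$ with the following property. Let $|u|\le c_0$ on $[0,T]$, $T\le1$. Let $R(t)\in[\sqrt\nu,1]$ be Lipschitz and nondecreasing, with $u_r/r\le\dot R/R$ for $r\ge R(t)$. If $\cP_uZ=S$, then
\[
\|Z(t)\|_{R(t)}\le C\|Z(0)\|_{R(0)}+C\int_0^t\|S(t')\|_{R(t')}\,dt'.
\]
\end{lemma}

\begin{proof}
The weight $W=W_{R(t)}$ satisfies $\partial_tW\le0$, $(\partial_t+u\cdot\nabla)W\le0$ and $|\nabla W|\le10\,\nu^{-1/2}W$. Put $q=\nu\nabla\chi$ and, integrating over $\cC$,
\begin{gather*}
I=\int W^4|q|^4,\qquad F=I+\int W^4|Z|^4,\\
J_1=\nu\int W^4|Z|^2|\nabla Z|^2,\qquad J_2=\nu\int W^4|q|^2|\nabla q|^2 .
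\end{gather*}
The coupling term in $\cP_u$ is $\nu\dv(u_3\nabla\chi\times e_3)$. Testing the system with $W^4|Z|^2Z$ and using Young's inequality gives
\[
\frac14\frac d{dt}\int W^4|Z|^4+J_1\le\Big(\frac14+3c_0\Big)J_1+CF+CF^{3/4}\|S\|_R .
\]
Next, $\partial_tq-\nu\Delta q=-\nabla(u\cdot q+2\nu\omega)+\nu\nabla S_2$. Testing with $W^4|q|^2q$ and integrating the first term on the right by parts gives
\[
\frac14\frac{dI}{dt}+J_2\le\frac14J_2+Cc_0\nu^{-1}I+CF+CF^{3/4}\|S\|_R .
\]
Finally, since $\int W^4\chi^2|q|^2\le\nu J_1$, another integration by parts gives
\[
I=\nu\int W^4|q|^2q\cdot\nabla\chi\le C\nu(J_1J_2)^{1/2}+C\nu(J_1I)^{1/2},
\]
so that $I\le C\nu(J_1+J_2)$. For small $c_0$ we obtain $\dot F\le CF+CF^{3/4}\|S\|_R$.
\end{proof}

Let $U[Z]$ be the Biot--Savart velocity of $B[Z]$, extended periodically to $\R^3$. To measure the effect of a field $v$ on a ring of radius $\varrho$ we use
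\[
[v]_\varrho=\varrho^{-1}\big\|\varpi_\varrho\,(|v^\#|+\varrho|\nabla v^\#|)\big\|_4,\qquad
\varpi_\varrho=\min\Big(1,\frac{r+\sqrt\nu}\varrho\Big)^6\max\Big(1,\frac r\varrho\Big)^{-2}.
\]

\begin{lemma}\label{BS}
Let $R,\varrho\in[\sqrt\nu,1]$, $Z=(\omega,\chi)$ and $U=U[Z]$. Then
\begin{align}
R^{-1/2}\|U\|_\infty+\|\nabla U\|_4&\le C\|Z\|_R,\label{BS1}\\
[U]_\varrho&\le C\min\big((R/\varrho)^{11/2},(R/\varrho)^{1/2}\big)\|Z\|_R.\label{BS2}
\end{align}
If $R\le\varrho$, then on $\varrho\cA$
\begin{equation}\label{BS3}
|U_r-\cT\omega|\le C\varrho^{3/2}(R/\varrho)^{11/2}\|Z\|_R .
\end{equation}
\end{lemma}

\begin{proof}
Let $\|Z\|_R=1$, so that $\|\max(1,r/R)^9B[Z]\|_4\le C$. By H\"older's inequality, a horizontal plane at vertical distance $z$ contributes at most $C\min(z^{-1/2},R^{3/2}z^{-2})$ to the Biot--Savart integral. This bounds $\|U\|_\infty$. The bound on $\nabla U$ is the Calder\'on--Zygmund inequality.

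We have $U^\#=U[Z^\#]$. On each horizontal plane, $\omega^\#e_3+\nu\nabla\chi^\#\times e_3$ is orthogonal to polynomials of degree at most $3$, and $\omega^\#x^\perp$ to those of degree at most $2$. For $r=|x'|\ge2R$, subtract from the kernel its Taylor polynomial in $y'$ of the corresponding degree. On $|y'|\le r/2$ the remainders are $O(|y'|^4(r+z)^{-6})$ and $O(|y'|^3(r+z)^{-5})$. They contribute $Cr^{-5}R^{11/2}$ and $Cr^{-4}R^{11/2}$. The Taylor polynomials on $|y'|>r/2$ obey the same bounds. The kernel itself contributes at most $Cr^{1/2}(R/r)^9$ there, by the first paragraph. With interior estimates for the div--curl system we obtain, on each shell $\Sigma_b=\{b\le r\le2b\}$ with $b\ge R$,
\begin{equation}\label{shell}
\|U^\#\|_{L^\infty(\Sigma_b)}+b^{1/2}\|\nabla U^\#\|_{L^4(\Sigma_b)}\le C(1+b)R^{11/2}b^{-5}.
\end{equation}
By \eqref{BS1}, the same bound holds with $b=R$ on the disc $\{r\le R\}$. If $R\le\varrho$, this disc and the dyadic shells contribute to $[U]_\varrho$ at most $C(R/\varrho)^{11/2}\min(b/\varrho,\varrho/b)^{1/2}$, which is summable. If $R\ge\varrho$, then \eqref{BS2} follows from \eqref{BS1}.

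On the plane $x_3=0$, the field $U_h-U_3x^\perp$ is divergence-free. Its radial component is $U_r$ and its curl is $\omega-2U_3-r\partial_rU_3$. Therefore $U_r=\cT\omega-\cT f$ with $f=2U_3^\#+r\partial_rU_3^\#$. For $x\in\varrho\cA$ and $|y|\sim b$ not comparable to $\varrho$, the kernel in \eqref{T} is $O(\varrho^{-1}\min(b/\varrho,\varrho/b)^4)$, while $\|f\|_{L^1(\Sigma_b)}\le C(1+b)R^{11/2}b^{-3}$. For $b\sim\varrho$ we use the $L^4$ bound in \eqref{shell}. Summation gives \eqref{BS3}.
\end{proof}

\section{Viscous flow}

The construction has three parameters, chosen in this order: $\delta$ is small, $\eps$ is small depending on $\delta$, and $D$ is large depending on both. They will be absolute constants. We write $o(1)$ for quantities which tend to zero as $D\to\infty$ with $\delta,\eps$ fixed, uniformly in everything else.

Put $\Omega_n=(1-\eps)^{-n}$. Choose $p_0\ge20$ with $(1-\eps)^{-p_0/2}\ge2D$, and let $p\ge p_0$. Choose $n_0$ so that
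\begin{equation}\label{n0}
\Omega_{n_0}\ge D,\qquad \sum_{n\ge n_0}p\,\Omega_n^{-1}\log\Omega_n\le D^{-1}.
\end{equation}
Set $r_{n_0}=\Omega_{n_0}^{-p/2}$ and
\[
r_{n+1}=\begin{cases}r_n^2&\text{if }r_n=\Omega_n^{-p/2},\\[2pt]
\min\big(r_n/D,\ \Omega_{n+1}^{-p/2}\big)&\text{otherwise.}\end{cases}
\]
Then
\begin{equation}\label{radii}
r_n\le\Omega_n^{-p/2}\le\frac{r_{n+1}}{r_n}\le\frac1D,\qquad
\sum_{k\ge n}\Omega_kr_k^{1/2}\le2\Omega_nr_n^{1/2}\le2D^{-4}.
\end{equation}
The set $\cN=\{n:r_n=\Omega_n^{-p/2}\}$ is infinite, because $r_n\Omega_n^{p/2}$ at least doubles between consecutive indices outside $\cN$. The wide gap after each $N\in\cN$ will make the rings inside ring $N$ negligible when $\nu\sim r_N^2$.

The datum is
\begin{equation}\label{datum}
u_0=\sum_{n\ge n_0}\Omega_n\Theta(r/r_n)\,(x^\perp-r^2e_3),\qquad
\curl u_0=\sum_{n\ge n_0}\Omega_n\,g(r/r_n)\,\xi .
\end{equation}
The terms have disjoint supports, so $|\nabla u_0|\le Cr^{-2/p}$. The field $u_0$ is two-dimensional, compactly supported and a steady Euler flow. The Navier--Stokes solution with this datum is $\bar u=e^{\nu t\Delta}u_0$, since its nonlinear term is a gradient.

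\begin{theorem}\label{stab}
Every Leray--Hopf solution $v$ on $[0,1]\times\cC$ satisfies
\[
\|v(t)-\bar u(t)\|_{L^2}\le\|v(0)-u_0\|_{L^2}\exp(C\nu^{-1/p}).
\]
\end{theorem}

\begin{proof}
Since $\bar u$ is bounded, Serrin's relative energy inequality \cite{Se} applies. With Gronwall's lemma it gives the estimate with the factor $\exp\int_0^1\|\nabla\bar u\|_{L^\infty}dt$. The bound on $\nabla u_0$ gives $\|\nabla\bar u(t)\|_{L^\infty}\le C(\nu t)^{-1/p}$.
\end{proof}

The next theorem shows that this amplification does occur, and that it persists until the perturbation has a size and a length scale independent of $\nu$.

\begin{theorem}\label{instab}
There are $c,c_1>0$ such that the following holds for all large $N\in\cN$, with $\nu=r_N^2/D^2$. There is a smooth, symmetric, divergence-free field $w_0$ with
\begin{equation}\label{small}
\|w_0\|_{H^m(\cC)}\le\exp(-c\nu^{-1/p})\qquad\text{for }N\ge N_0(m),\quad m=0,1,\dots,
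\end{equation}
such that the solution $u$ of \eqref{NS} with datum $u_0+w_0$ has these properties.
\begin{enumerate}
\item[(a)] It is symmetric and bounded on $[0,1]$, and $u=U[Z]$ with $\|Z(t)\|_{R}\le1$ for $R=1$.
\item[(b)] $\sup_{t\le1/6}\|\nabla(u-\bar u)(t)\|_4\to0$ as $N\to\infty$.
\item[(c)] At some time $\tau\le1/2$ we have $\|u_r(\tau)\|_{L^4(r_{n_0}\cA)}\ge c_1$.
\end{enumerate}
\end{theorem}

The rest of this section is devoted to the proof. Fix a large $N\in\cN$ and $\nu=r_N^2/D^2$, and put
\[
w_0=U[(\omega_{\rm in},0)],\qquad
\omega_{\rm in}=2\Omega_Ne^{-\Omega_N/4}(\re\zeta_*)(x'/r_N),
\]
where $\omega_{\rm in}$ is extended from the plane as a symmetric function. Since $\Omega_N=(D^2\nu)^{-1/p}$, and $w_0=w_0^\#$ decays as in \eqref{shell}, we have \eqref{small} with $c=D^{-2/p}/5$.

The datum is bounded, so there is a unique bounded solution $u$ for a short time. It is smooth for $t>0$ and symmetric, it is a Leray--Hopf solution, and it continues as long as it stays bounded. Put $w=u-\bar u$.

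We split the vorticity according to the ring from which it came. For $n_0\le k<N$ let $\bar\omega_k$ be the heat flow of $\Omega_kg(r/r_k)$. Let $\bar\omega_N$ be the heat flow of $\sum_{k\ge N}\Omega_kg(r/r_k)$. The pairs $\bar Z_k=(\bar\omega_k,-2t\bar\omega_k)$ solve $\cP_{\bar u}\bar Z_k=0$. Define $Z_k$ by
\[
\cP_u(\bar Z_k+Z_k)=0,\qquad Z_k(0)=0\ \ (k<N),\qquad Z_N(0)=(\omega_{\rm in},0).
\]
By \eqref{vort} and uniqueness for the linear vorticity equation, $\bar u=\sum U[\bar Z_k]$ and $w=\sum U[Z_k]$. Also
\begin{equation}\label{source}
\cP_uZ_k=S_k:=\big(-w^\#\cdot\nabla\bar\omega_k-2\nu t(\nabla\bar\omega_k\times e_3)\cdot\nabla w_3^\#,\ \ 2t\,w^\#\cdot\nabla\bar\omega_k\big).
\end{equation}
The $x_3$-average of $w$ has dropped out because $\bar\omega_k$ is radial.

Let $\beta(t)=\|\nabla w(t)\|_4$. By symmetry $w_h$ vanishes on the axis, so Morrey's inequality gives $|w_h|\le C_1r^{1/2}\beta$. Since $u_r=w_r$, the radii
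\[
R_k(t)=\Big(r_k^{1/2}+C_1\int_0^t\beta\,dt'\Big)^2
\]
satisfy the differential condition of Lemma \ref{energy} for both $u$ and $\bar u$.

\begin{lemma}\label{apriori}
The solution exists on $[0,1]$ and satisfies Theorem \ref{instab}(a). Moreover $\|u\|_\infty+\|\nabla u\|_4+R_{n_0}=o(1)$, and
\begin{equation}\label{old}
\Big\|\sum_{i\ge k}Z_i(t)\Big\|_{R_k(t)}\le C\Omega_kr_k^{1/2}\qquad(n_0\le k\le N).
\end{equation}
\end{lemma}

\begin{proof}
As long as $|u|\le c_0$ and $R_{n_0}\le1$, apply Lemma \ref{energy} to $\sum_{i\ge k}(\bar Z_i+Z_i)$ and to $\sum_{i\ge k}\bar Z_i$. By \eqref{radii}, both obey the bound \eqref{old}. For $k=n_0$ this and \eqref{BS1} give $\|u\|_\infty+\|\nabla u\|_4+\beta\le CD^{-4}$. The two conditions therefore persist up to time $1$.
\end{proof}

We now describe ring $k$ in its own variables $y=x'/r_k$ and $s=\Omega_kt$. Let $\Omega_k\zeta_k$ be the first component of $Z_k$, and put
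\begin{gather*}
v_k=\frac{w_r}{\Omega_kr_k},\qquad e_k=\frac{(w-U[Z_k])_r}{\Omega_kr_k},\qquad
X_k=\frac{\|Z_k\|_{r_k}}{\Omega_kr_k^{1/2}},\qquad
H_k=\frac{[w-U[Z_k]]_{r_k}}{\Omega_kr_k^{1/2}},\\
d_k(t)=\frac1D+\frac{\sup_{t'\le t}\beta(t')}{\Omega_kr_k^{1/2}}+r_k^{-1/2}\int_0^t\beta\,dt'.
\end{gather*}
Thus $H_k$ measures the influence of the other rings, and $\|e_k\|_{L^4(\cA)}\le CH_k$. The quantity $d_k$ measures the departure from the linear regime. Define $\zeta_k^0$ and $h_k$ by
\[
\partial_s\zeta^0_k+\Theta\partial_\theta\zeta_k^0=-g'v_k,\qquad \zeta_k^0(0)=\zeta_k(0),\qquad h_k=v_k-\cT\zeta_k^0 .
\]
Lemma \ref{ring} applies to $\zeta^0_k$ and $h_k$. It defines an amplitude $a_k$, with $a_N(0)=e^{-\Omega_N/4}$ and $a_k(0)=0$ for $k<N$. For a quantity $f$ attached to ring $k$, let
\[
\hat f(t)=\sup_{t'\le t}e^{\Omega_k(t-t')/2}|f(t')|,\qquad\text{and put}\qquad Q_k=|a_k|+\hat H_k .
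\]

\begin{lemma}\label{one}
There is $d_*\in(0,1)$, depending only on $g$, such that whenever $d_k(t)\le d_*$,
\begin{gather}
X_k\le CQ_k,\qquad
\Big|\frac1{\Omega_k}\frac{da_k}{dt}-\lambda a_k-\ell(e_k)\Big|\le Cd_k^{1/7}Q_k,\label{one1}\\
|\cM(\zeta_k)-\cM(\zeta_*)a_k|+\|v_k-\cT(2\re(a_k\zeta_*))\|_{L^4(\cA)}\le C(d_k^{1/7}|a_k|+\hat H_k).\label{one2}
\end{gather}
\end{lemma}

\begin{proof}
We drop the index from $\zeta,v,e,h,a,X,H,d$, and measure $v,e,h$ in $L^4(\cA)$. Put $V=[w]_{r_k}/(\Omega_kr_k^{1/2})$, so that $V\le CX+H$ by \eqref{BS2}. Put $Y=\hat a+\hat h+\hat H$.

\emph{The source.} Let $\vartheta=\nu t/r_k^2\le D^{-2}$. In the variable $y$, for $j=1,2$,
\[
W_{r_k}|\nabla^jg|\le C\varpi_{r_k},\qquad W_{r_k}|\nabla^j(e^{\vartheta\Delta}g-g)|\le C\vartheta\,\varpi_{r_k}.
\]
Near the origin this holds because the derivatives of $e^{\vartheta\Delta}g$ are $O(\vartheta^4)$ there, while $\varpi_{r_k}\ge\vartheta^3$.

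For $k=N$ there is also the heat flow $\omega'$ of the rings inside ring $N$. Its datum has $L^4$ norm at most $C\Omega_Nr_N$ and is supported in $\{r\le Cr_N^2\}$. Gaussian bounds give, in the variable $x$ and for large $N$,
\[
W_{r_N}\varpi_{r_N}^{-1}\big(|\nabla\omega'|+\sqrt{\nu t}\,|\nabla^2\omega'|\big)\le CD^6(\nu t)^{-3/4}\Omega_Nr_N\le D^{-1}s^{-3/4}\,\Omega_N/r_N .
\]
The terms of $\|S_k\|_{r_k}$ which contain $\nabla w$ or $\nabla^2\bar\omega_k$ carry an extra factor $\nu t$. Hence
\begin{equation}\label{S}
\Omega_k^{-2}r_k^{-1/2}\|S_k\|_{r_k}\le C\|v\|+CD^{-1}(1+s^{-3/4})V .
\end{equation}
In the same way, the first component of $\Omega_k^{-2}S_k$ is $-g'v+F_1$, where the weighted $L^4(dy)$ norm of $F_1$ is bounded by the last term of \eqref{S}.

\emph{A strong bound.} By \eqref{stable}, $\|\zeta^0-2\re(a\zeta_*)\|_2\le C\hat h$. Since $\cT$ maps $L^2(\cA)$ to $L^4(\cA)$, we get $\|v\|\le C(|a|+\hat h)$, and then $\|\zeta^0\|_4\le CY$ from its equation. As $R_k(t)\le Cr_k$, Lemma \ref{energy} and \eqref{S} give $\hat X\le C(\hat a+\hat h+D^{-1}\hat V)$. Thus
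\begin{equation}\label{XY}
\hat X+\hat V+\|\zeta^0\|_4\le CY .
\end{equation}

\emph{A weak bound.} On the plane $x_3=0$, symmetric functions are transported by the divergence-free field $b=(u_h-u_3x^\perp)/(\Omega_kr_k)$. With $G=\Theta y^\perp$ we have
\begin{equation}\label{drift}
|b-G|\le Cd\,(1+|y|)^2 .
\end{equation}
Indeed, $w_h$ contributes at most $Cd|y|^{1/2}$, and $u_3x^\perp$ at most $|y|/\Omega_k$. In $\bar u_h$, the inner rings contribute $C/D$, and ring $k$ differs from $G$ by $CD^{-2}$. An outer ring $i<k$ contributes $C(r_k/r_i)(1+|y|^2)$, because $|e^{\vartheta\Delta}G(z)|\le C(|z|^2+\vartheta)$.

The difference $E=\zeta-\zeta^0$ vanishes at $s=0$ and satisfies
\[
\partial_sE+\Theta\partial_\theta E=-\dv((b-G)\zeta)+\frac\nu{\Omega_kr_k^2}(\Delta_y+r_k^2\partial_\theta^2)\zeta+F_1+F_2 .
\]
Here $F_2=\nu\Omega_k^{-1}r_k^{-2}(\nabla_y\chi\times e_3)\cdot\nabla_yu_3$, and $\Omega_k\chi$ is the second component of $Z_k$. Let $\|\cdot\|_*$ be the norm dual to test functions with $|\phi|+|\nabla\phi|+|\nabla^2\phi|\le(1+|y|)^4$. We have $\int(1+|y|)^6|\zeta|\,dy\le CX$. Moving the derivative from $\chi$ to $\phi$ gives
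\[
\|F_2\|_*\le C\nu\Omega_k^{-1}r_k^{-3/2}\|\nabla u\|_4X\le CX/D .
\]
So the right side of the equation for $E$ has norm at most $Cd(1+s^{-3/4})(X+V)$. The flow of $\Theta\partial_\theta$ increases $\|\cdot\|_*$ by a factor of at most $C(1+s)^2$. Therefore $\|E\|_*\le CdY$.

For $x\in\cA$, cut off the kernel of $\cT$ smoothly at distance $\eta$ from its four singular points. This gives $|\cT E(x)|\le C\eta^{1/2}\|E\|_4+C\eta^{-3}\|E\|_*$. With $\eta=d^{2/7}$ we obtain $|\cT E|\le Cd^{1/7}Y$ on $\cA$.

\emph{Conclusion.} By \eqref{BS3}, $h-e=\cT E+O(r_kX)$ on $\cA$. Hence $\|h-e\|\le Cd^{1/7}Y$. Since $d$ is nondecreasing, $\hat h\le Cd^{1/7}Y+C\hat H$. Solving the equation for $a$ backward from time $s$, and using $\re\lambda=1$, we get $\hat a\le|a|+C\hat h$. For small $d_*$ it follows that
\[
Y\le CQ_k,\qquad \hat h\le C(d^{1/7}|a|+\hat H).
\]
These bounds, with \eqref{stable}, \eqref{XY} and $|\cM(E)|\le C\|E\|_*$, give \eqref{one1} and \eqref{one2}.
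\end{proof}

We turn to the interaction between the rings. Put
\[
\sigma_n=\frac{\Omega_{n+1}r_{n+1}^6}{\Omega_nr_n^6},\qquad
\sigma_{k,n}=\prod_{i=k}^{n-1}\sigma_i,\qquad
\Lambda=\eps^{-2},\qquad \pi_{k,n}=\Lambda^{n-k}\sigma_{k,n}.
\]
By \eqref{BS2}, ring $i$ contributes to $H_k$ at most $C\sigma_{k,i}X_i$ if $i>k$, and at most $C(r_i/r_k)X_i$ if $i<k$. Since $\Lambda\sigma_ir_i/r_{i+1}\le2\Lambda D^{-5}$,
\begin{equation}\label{outer}
\sum_{i<k}\frac{r_i}{r_k}\,\pi_{i,k}=o(1).
\end{equation}

\begin{defn}
Ring $n$ is \emph{primed} at time $\tau$ if $A_0=|a_n(\tau)|$ lies in $(0,D^{-1}]$,
\[
\hat H_n(\tau)\le\eps^{1/2}A_0,\qquad Q_k(\tau)\le\eps^{1/2}\Lambda\,\pi_{k,n}A_0\quad(k<n),
\]
and either $n=N$ and $\tau=0$, or else $n<N$, $\sigma_n\le\eps^{1/2}A_0$ and $d_{n+1}(\tau)\le1$.
\end{defn}

\begin{lemma}\label{relay}
Let ring $n$ be primed at time $\tau$, and suppose that $\tau+2\Omega_n^{-1}\log(1/A_0)<1$. Then there is a time $\tau'=\tau+S/\Omega_n$, with $\frac45\log(\delta/A_0)\le S\le\frac65\log(\delta/A_0)$, such that
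\[
|a_n(\tau')|=\delta,\qquad d_n(\tau')\le C\delta,\qquad \hat H_n(\tau')=o(1).
\]
If $n>n_0$, ring $n-1$ is primed at time $\tau'$.
\end{lemma}

\begin{proof}
In this proof all quantities are functions of $s=\Omega_n(t-\tau)$. When $n=N$, the terms containing $r_{n+1}$, $\sigma_n$ or $\Gamma$ are absent. Put
\[
A(s)=|a_n|,\qquad \cE(s)=A(s)+\Lambda A_0e^{(1-\eps/2)s}.
\]
Consider the maximal interval $[0,S]$ on which $A\le\delta$ and
\begin{gather}
A(s')\le2e^{-(1-\eps/2)(s-s')}A(s)\quad(s'\le s),\label{b1}\\
d_n\le d_*,\qquad \hat H_n\le A,\qquad Q_k\le\pi_{k,n}\cE\quad(k<n).\label{b2}
\end{gather}
These inequalities are strict at $s=0$. By \eqref{b1}, $S\le2\log(1/A_0)$, so the interval ends before $t=1$. Also $\cE\le3\Lambda A$, and $\cE$ satisfies \eqref{b1}. Since $d_k\le d_n$ for $k\le n$, Lemma \ref{one} applies to all these rings. In Steps 1--3 we improve \eqref{b1} and \eqref{b2}.

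\emph{Step 1: the inner rings.} By \eqref{BS1}, \eqref{old}, \eqref{one1} and \eqref{outer},
\[
\beta\le C\Omega_n\big(r_n^{1/2}A+r_{n+1}^{1/2}\big),\qquad
\int_0^t\beta\,dt'\le Cr_n^{1/2}A+Cr_{n+1}^{1/2}(1+s).
\]
For times before $\tau$ we used $d_{n+1}(\tau)\le1$. Since $A_0\ge\sigma_n$, we have $s\le2\log(1/\sigma_n)$, so $(r_{n+1}/r_n)^{1/2}(1+s)=o(1)$. It follows that
\begin{equation}\label{d}
d_n\le CA+o(1)<d_*,\qquad d_k=o(1)\quad(k<n),
\end{equation}
and that $R_{n+1}\le Cr_nA^2+Cr_{n+1}(1+s)^2\le r_n$. By \eqref{old} and \eqref{BS2}, all the rings inside ring $n$ together contribute at most $C\sigma_{k,n}\Gamma$ to $H_k$ for $k\le n$, where
\begin{equation}\label{Gamma}
\Gamma=\Big(\frac{r_{n+1}}{r_n}\Big)^{1/2}\Big(\frac{R_{n+1}}{r_n}\Big)^{11/2}\le o(1)A+C\sigma_ne^{s/2}.
\end{equation}
No other information about those rings will be used.

\emph{Step 2: ring $n$.} By \eqref{outer}, the outer rings contribute $o(1)A$ to $H_n$. From \eqref{Gamma}, \eqref{b1} and the priming conditions,
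\begin{equation}\label{Hn}
\Gamma+\hat H_n\le o(1)A+C\eps^{1/2}A_0e^{s/2}\le A/2 .
\end{equation}
Thus \eqref{one1} and \eqref{d} give
\begin{equation}\label{an}
\Big|\frac{da_n}{ds}-\lambda a_n\Big|\le\cR:=o(1)A+CA^{8/7}+C\eps^{1/2}A_0e^{s/2}.
\end{equation}
By \eqref{b1}, $\int_{s'}^s\cR/A\le o(1)(s-s')+C\delta^{1/7}+C\eps^{1/2}$. For small $\delta$ and $\eps$ we conclude that
\begin{equation}\label{growth}
\Big|\log\frac{A(s)}{A(s')}-(s-s')\Big|\le o(1)(s-s')+\frac12 .
\end{equation}
This improves \eqref{b1}.

\emph{Step 3: the outer rings.} Let $k<n$. For $k<i<n$ we have $\sigma_{k,i}\pi_{i,n}=\Lambda^{k-i}\pi_{k,n}$. With \eqref{outer} and \eqref{Hn}, this gives $H_k\le C\Lambda^{-1}\pi_{k,n}\cE$, and so
\[
\hat H_k(s)\le e^{s/2}Q_k(0)+C\Lambda^{-1}\pi_{k,n}\cE(s).
\]
Since $\Omega_k/\Omega_n\le1-\eps$, \eqref{one1} and \eqref{d} give $\frac d{ds}|a_k|\le(1-\frac34\eps)|a_k|+C\hat H_k$. We integrate, using \eqref{b1} for $\cE$, and find
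\[
Q_k(s)\le Ce^{(1-3\eps/4)s}Q_k(0)+\frac C{\eps\Lambda}\pi_{k,n}\cE(s)\le C\eps^{1/2}\pi_{k,n}\cE(s)\le\tfrac12\pi_{k,n}\cE(s).
\]
This completes the improvement of \eqref{b2}.

The interval can therefore end only when $A(S)=\delta$. Since $A_0\le D^{-1}$, \eqref{growth} gives the bounds on $S$, and also
\begin{equation}\label{long}
A_0e^{(1-\eps/2)S}\le2\delta e^{-\eps S/4}=o(1).
\end{equation}
The assertions about $d_n$ and $\hat H_n$ follow from \eqref{d}, \eqref{Hn} and \eqref{long}. Moreover $\cE(S)\le2\delta$, so
\begin{equation}\label{end}
Q_k(S)\le\delta\,\pi_{k,n}\qquad(k<n).
\end{equation}

\emph{Step 4: priming the next ring.} Let $n>n_0$ and $\sigma=\sigma_{n-1}$. The rings outside ring $n-1$ contribute $o(1)\sigma A$ to $H_{n-1}$. Hence $H_{n-1}\le C\sigma A$, and by \eqref{long}
\begin{equation}\label{Hnext}
\hat H_{n-1}(S)\le C\sigma\delta .
\end{equation}
Next we compute the contribution of $Z_n$ to the mode $l=4$ of $e_{n-1}$ on $\cA$. By \eqref{BS3} and \eqref{T} it is
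\[
\frac i{4\pi}\,\sigma\,\cM(\zeta_n)\,|y|^{-5}+O\Big(\sigma\Big(r_{n-1}+\frac{r_n}{r_{n-1}}\Big)X_n\Big).
\]
The error $\sigma X_nr_n/r_{n-1}$ accounts for the part of $\zeta_n$ in $\{r\ge r_{n-1}/2\}$, and is bounded using the fifth moment of $\zeta_n$. We now use \eqref{one2} for ring $n$, \eqref{Hn} for the inner rings, and \eqref{one1} for ring $n-1$, where $Q_{n-1}\le3\Lambda^2\sigma A$ and $d_{n-1}=o(1)$. The result is
\[
\frac{da_{n-1}}{ds}=(1-\eps)(\lambda a_{n-1}+c_*\sigma a_n)+O(\sigma\cR).
\]
Put
\[
z=a_{n-1}-Ka_n,\qquad K=\frac{(1-\eps)c_*\sigma}{\eps\lambda}.
\]
By \eqref{an}, $dz/ds=(1-\eps)\lambda z+O(|K|\cR)$, and $|z(0)|\le C\Lambda^2\sigma A_0$. From \eqref{b1} and \eqref{long},
\[
|z(S)|\le o(1)\sigma+C|K|\int_0^Se^{(1-\eps)(S-s)}\cR\,ds\le|K|\delta\,\big(C\delta^{1/7}+o(1)\big)\le\tfrac12|K|\delta .
\]
Therefore the new amplitude $A_0'=|a_{n-1}(S)|$ satisfies
\[
\frac{\delta\sigma}{C\eps}\le A_0'\le\delta\Lambda\sigma\le D^{-1},
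\]
the upper bound coming from \eqref{end}. Take $\eps$ so small that $C\eps/\delta\le\eps^{1/2}$. Then $\sigma\le\eps^{1/2}A_0'$, and $\hat H_{n-1}(S)\le\eps^{1/2}A_0'$ by \eqref{Hnext}. For $k<n-1$, \eqref{end} gives
\[
Q_k(S)\le\delta\sigma\Lambda\,\pi_{k,n-1}\le\eps^{1/2}\Lambda\,\pi_{k,n-1}A_0'.
\]
Since $d_n(\tau')\le1$, ring $n-1$ is primed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab}]
We have already proved \eqref{small} and (a). At time $0$ we have $H_N=0$, and $Q_k\le C\sigma_{k,N}|a_N(0)|$ for $k<N$. So ring $N$ is primed, with $A_0=e^{-\Omega_N/4}$. For large $N$, Lemma \ref{relay} gives a time $\tau_N\in[\frac16,\frac3{10}]$ at which ring $N-1$ is primed. Since $d_N(\tau_N)\le1$, we have $\beta\le\Omega_Nr_N^{1/2}$ on $[0,\frac16]$, which proves (b).

We continue by descending induction on $n$. For $n<N$, \eqref{radii} gives $A_0\ge\sigma_n\ge\Omega_n^{-3p}$, so $2\Omega_n^{-1}\log(1/A_0)\le6p\,\Omega_n^{-1}\log\Omega_n$. By \eqref{n0} these times add up to at most $6/D$. Hence Lemma \ref{relay} applies at every step, and gives $\tau\le\frac12$ with
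\[
|a_{n_0}(\tau)|=\delta,\qquad d_{n_0}(\tau)\le C\delta,\qquad \hat H_{n_0}(\tau)=o(1).
\]
Since $\cT\zeta_*\not\equiv0$ on $\cA$, \eqref{one2} gives $\|v_{n_0}(\tau)\|_{L^4(\cA)}\ge\delta/C$. This is (c), with $c_1=\delta\,\Omega_{n_0}r_{n_0}^{3/2}/C$.
\end{proof}

\section{Inviscid flow}

We can now state and prove the main result.

\begin{theorem}\label{main}
There is $p_0$ such that for every $p\ge p_0$ there are constants $c,C>0$ and a compactly supported, two-dimensional, steady Euler flow $u_0$ on $\cC$, with $|\nabla u_0|\le C|x'|^{-2/p}$, for which the following hold.
\begin{enumerate}
\item[(i)] If $u^\nu$ are Leray--Hopf solutions with $\|u^\nu(0)-u_0\|_{L^2}\le\exp(-C\nu^{-1/p})$, then $u^\nu\to u_0$ in $L^\infty(0,1;L^2)$ as $\nu\to0$.
\item[(ii)] There are $\nu_j\to0$ and Leray--Hopf solutions $u^j$ with viscosity $\nu_j$, smooth for $0<t\le1$, such that for every $m$ and all large $j$
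\[
\|u^j(0)-u_0\|_{H^m}\le\exp(-c\nu_j^{-1/p}),
\]
and $u^j\to u$ in $C([0,1];L^2)$. The viscosity solution $u$ equals $u_0$ for $t\le1/6$, and is not two-dimensional at any time in some open interval. It is helical, conserves energy, and belongs to $L^\infty(0,1;C^\alpha_{\rm loc})$ for every $\alpha<1-2/p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $u_0$ from \eqref{datum}. Part (i) follows from Theorem \ref{stab}, with a larger $C$, because $e^{\nu t\Delta}u_0\to u_0$ in $L^2$ uniformly on $[0,1]$.

For (ii), let $u^j$ be the solutions of Theorem \ref{instab}, with times $\tau_j$ as in (c). By (a) and the energy inequality, they are bounded in $L^\infty(0,1;H^1\cap W^{1,4})$, and $\partial_tu^j$ is bounded in $L^\infty(0,1;H^{-1})$. Along a subsequence, $\tau_j\to\tau_*$ and $u^j\to u$, both in $C_w([0,1];L^2)$ and uniformly on compact subsets of $[0,1]\times\cC$. The limit is a symmetric weak solution of the Euler equations with datum $u_0$.

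Since $u$ is bounded in $H^1\cap L^\infty$, we have $\partial_tu\in L^\infty(0,1;L^2)$, and $u$ conserves energy. Thus $\|u^j(t)\|_{L^2}\le\|u^j(0)\|_{L^2}\to\|u(t)\|_{L^2}$, and the convergence is strong in $C([0,1];L^2)$. By (b), $u=u_0$ on $[0,\frac16]$.

By (c), $u_r(\tau_*)\not\equiv0$, and by continuity the same holds on an interval around $\tau_*$. A symmetric divergence-free field with nonzero radial component depends on $x_3$.

Finally, $\curl u^j=\omega^j\xi+\nu_j\nabla\chi^j\times e_3$ with $\omega^j,\chi^j$ bounded in $L^2\cap L^4$. Hence $\curl u=\omega\xi$. The third component of the vorticity equation reads
\[
\partial_t\omega+u\cdot\nabla\omega=\omega\,\xi\cdot\nabla u_3=0 .
\]
The field $u$ is bounded, divergence-free and in $L^\infty(0,1;H^1)$, and $\omega\in L^\infty(0,1;L^2)$. By the DiPerna--Lions theorem \cite{DL}, $\omega$ is a renormalized solution, so $\omega(t)$ has the same distribution as $\omega(0)$. It follows that $u\in L^\infty(0,1;W^{1,q}_{\rm loc})$ for all $q<p$. Morrey's inequality on horizontal planes and the helical symmetry give the H\"older bound.
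\end{proof}

\begin{rem}
Vertical translation fixes $u_0$ and preserves the size of the perturbation. Only finitely many translations fix $u$, so $u_0$ has a continuum of viscosity solutions. If the perturbation is translated by a uniformly distributed random amount, then the random data converge to $u_0$ at the rate in (ii), while the solutions converge to a random Euler flow which is not deterministic.
\end{rem}

\begin{rem}
The datum \eqref{datum} is also axi-symmetric. A symmetric field which is axi-symmetric is independent of $x_3$, so $u$ breaks the axial symmetry as well.
\end{rem}

\section{Comments and conclusions}

Theorem \ref{main} shows that vanishing viscosity with strongly convergent data neither preserves two-dimensional symmetry nor selects a unique Euler solution. This remains so if the data converge faster than every power of $\nu$ in every Sobolev norm. The exponent $1/p$ has a simple meaning: it gives the growth rate $\nu^{-1/p}$ of the smallest ring that survives diffusion for a time of order one.

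The result has the following limits. The datum has a nonzero third component, which cancels the helical swirl, and we use the helical symmetry of $\R^2\times\T$. We do not know whether a datum of the form $(u_0^1,u_0^2,0)$, or a datum in the periodic box, shows the same behavior. The instability is proved along a sequence of viscosities and for a chosen helical perturbation; general three-dimensional noise would require control of the inner rings without symmetry. Finally, the resonance between consecutive rings forces $p$ to be large. The optimal power of $\nu$ in Theorem 4.4 of \cite{BLNNT}, for general data of finite energy, is therefore not determined here.

\end{document}
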